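# Analytic self-similar solutions and highly regular naked singularities for the Einstein equations with a complex scalar field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spherically symmetric, continuously self-similar solutions of the Einstein equations coupled to one massless complex scalar field in 3+1 dimensions. Smoothness at the centre and on the past light cone of the singularity defines a nonlinear eigenvalue problem, which Hirschmann and Eardley posed and studied numerically. We prove that it has infinitely many real analytic solutions, and we find the asymptotics of their frequencies. We also construct self-similar naked singularities of class $C^N$ for every $N$. The proof is a two-parameter shooting argument without computer assistance. It balances the winding of an orbit around a focus against an exponentially small Stokes term.

## 1. Introduction

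We are concerned with the system
$$\operatorname{Ric}_{\mu\nu}=2\operatorname{Re}(\partial_\mu\phi\,\partial_\nu\bar\phi),\qquad \Box_g\phi=0\tag{1.1}$$
in 3+1 dimensions, and with its solutions of the form
$$g=r^2\big(E(\rho)(-d\tau^2+d\rho^2)+g_{S^2}\big),\qquad r=e^{-\tau}R(\rho),\qquad \phi=e^{i\omega\tau}f(\rho).\tag{1.2}$$
Given $\omega>0$ and $\lambda>0$, there is one such solution with a regular centre at $\rho=0$, $R'(0)=1$ and $\omega f(0)=\sqrt\lambda$. Its scalar curvature at the centre is $-2\lambda e^{2\tau}$, where $e^{-\tau}$ is the proper time left before the singularity.

The past light cone of the singularity corresponds to $\rho=\infty$. In general the solution contains there a term of non-real order. Smoothness requires the complex coefficient of this term to vanish, which gives two equations for $(\omega,\lambda)$. This is the eigenvalue problem of Hirschmann and Eardley [9].

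For $\lambda>4/3$ let
$$S(\lambda)=\frac12\Big(\lambda+\log(\lambda-1)-\frac{\pi}{3\sqrt3}\Big),\qquad \Theta(\lambda)=\int_{4/3}^\lambda\frac{\sqrt{z(3z-4)}}{2(z-1)}\,dz .$$
The function $S$ is increasing and $S(7/5)<0<S(3/2)$. We denote its zero by $\lambda_*$ and set $I=[7/5,3/2]$. Our main result is the following.

**Theorem 1.1.** *For every large integer $n$ there are $\omega_n>0$ and $\lambda_n\in I$ such that the corresponding solution is real analytic from the centre up to and across the past light cone. Moreover*
$$\lambda_n\to\lambda_*,\qquad n\,\omega_n^2\to1+\Theta(\lambda_*)/\pi .$$
*On the cone the Hawking mass $M$ satisfies $2M/r=\frac12-\frac18\omega_n^2(1+o(1))$. In particular, infinitely many of these solutions are geometrically distinct.*

For the second result we use the Bondi coordinates $(s,r)$, where $s=\tau-\rho$.

**Theorem 1.2.** *For all small $\omega>0$ and all $\lambda\in I$, the solution has a self-similar extension to $\{s\in\mathbb R,\ r\ge0\}$ with the following properties.*

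1. *It solves (1.1), is of class $C^N$ with $N=\lfloor\omega^{-2}\rfloor$, and is analytic off the past light cone.*
2. *$\sup 2M/r<1$, so no sphere of symmetry is trapped or marginally trapped.*
3. *Each ingoing radial null geodesic outside the cone has finite affine length to the future, and $r$ has a positive limit along it.*

Properties 2 and 3 say that the singularity is naked, in the same sense as for the exactly self-similar solutions of Christodoulou [4].

The paper is arranged as follows. In Section 2 we reduce (1.1) to a first order system, which is singularly perturbed for small $\omega$. In Section 3 we follow the orbit from the centre to the cone and define the coefficient that has to vanish. Section 4 contains the two main estimates:

1. The *Winding Lemma* computes the size and phase of the contribution from a spiral that the orbit makes after leaving the centre.
2. The *Stokes Lemma* computes a second contribution. It comes from a turning point beyond the cone, and it is nonzero because a certain formal series diverges.

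The two contributions are made to cancel in Section 5. Theorem 1.2 is proved in Section 6, and a linear estimate is postponed to Appendix A.

Let us describe earlier work. Hirschmann and Eardley [9] found numerically one solution with $\omega>0$, namely $\omega\approx1.9154$. To our knowledge, no solution of their problem with $\omega\neq0$ has previously been proved to exist. For a real field, Christodoulou [4] constructed naked singularities from $C^{1,\alpha}$ data; see also [3]. His planar system is our limit $\omega=0$. The charged examples of Zheng [15] also have $C^{1,\alpha}$ data. In the discretely self-similar class, Reiterer and Trubowitz [14] obtained with computer assistance an analytic solution on a neighbourhood of the past of the singularity, and Cicortas and Kehle [5] constructed exterior regions. Cicortas and Rodnianski [6] recently obtained locally naked singularities from $C^3$ data in 2+1 dimensions. Smooth self-similar solutions are known for other matter models [2, 8].

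Several ideas used below have a history. Winding around a focus produces infinitely many profiles in [1]. The regime of a large exponent at a sonic point was exploited in [12], and was related to the divergence of a limiting series in [10]. Detecting exponentially small terms at turning points, by continuation into the complex plane, goes back to [11, 13]. Here the exponent is not real, so the sign change across integer resonances used in [10, 12] is unavailable. The identity (5.1) takes its place.

## 2. Reduction to a first order system

Let $\partial_\pm$ be the derivatives with respect to $\tau\pm\rho$. In spherical symmetry, (1.1) consists of the wave equation and
$$\partial_+\partial_-r^2=-\tfrac12r^2E,\qquad \partial_\pm\Big(\frac{\partial_\pm r}{r^2E}\Big)=-\frac{|\partial_\pm\phi|^2}{rE}.$$
The angular equation follows from the Bianchi identity, since $dr\ne0$. A prime denotes $d/d\rho$. We set
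$$\varepsilon=\omega^2,\quad \Lambda=2/\varepsilon,\quad h=R'/R,\quad \kappa=\varepsilon|f|^2,\quad f'/f=\varepsilon q+i\omega p .$$
The wave equation is $f''+2hf'+(\omega^2+2i\omega)f=0$, and the whole system becomes
$$\begin{aligned}h'&=1-h^2-\kappa(1+2hp+p^2+\varepsilon q^2),& p'&=-2(1+hp)-2\varepsilon pq,\\ q'&=-2hq+p^2-1-\varepsilon q^2,& \kappa'&=2\varepsilon q\kappa,\end{aligned}\tag{2.1}$$
together with
$$E=h'+2h^2-2,\qquad E'=-2(h+\kappa p)E.\tag{2.2}$$
The second relation in (2.2) is a consequence of the first and of (2.1).

We recall the Briot–Bouquet theorem. Suppose that $\Psi$ is holomorphic, $\Psi(0,y_0)=0$, and no eigenvalue of $\Psi_y(0,y_0)$ is a positive integer. Then $t\,dy/dt=\Psi(t,y)$ has a unique holomorphic solution with $y(0)=y_0$, and it depends holomorphically on parameters.

Applied to $(h-1/\rho,p,q,\kappa)$ with initial value $(0,0,0,\lambda)$, this gives the solution with regular centre for all $\varepsilon\ge0$. The functions $h,p,q$ are odd and $\kappa$ is even, so $(g,\phi)$ is analytic at the centre. By (2.2), $E>0$ and $h>1$ along this solution.

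Put $z=h^2$ and define $u,c,b,w$ by
$$\begin{aligned}E&=(z-1)(1+u),& -2\kappa p&=2hu+(z-1)c,\\ 2\omega\kappa q&=(z-1)b,& \kappa(1-p^2-\varepsilon q^2)&=(z-1)w .\end{aligned}$$
Then $\kappa(1+p^2+\varepsilon q^2)=(z+1)u+(z-1)hc$, whence
$$w^2=(u+hc)^2-c^2-b^2,\qquad 2\kappa=(z+1)u+(z-1)(hc+w).$$
We use $(h,u,c,b)$ as variables only near $u=w=1$, $c=b=0$. There (2.1) is equivalent, for $h\neq1$, to
$$\begin{aligned}h'&=(z-1)(u-1),& u'&=(z-1)(1+u)c,\\ c'&=2w-2u^2-4huc,& b'&=-2hub-2\omega w .\end{aligned}\tag{2.3}$$

With $x=re^s$ and $\phi=e^{i\omega s}F(x)$ we have $x'=(h-1)x$ and
$$\begin{gathered}g=-(1+u)(1+h)\,r\,ds\,\big((1+h)r\,ds+2\,dr\big)+r^2g_{S^2},\qquad 1-\frac{2M}r=\frac1{1+u},\\ x\frac{dh}{dx}=(h+1)(u-1),\qquad \frac xF\frac{dF}{dx}=\frac{\omega}{2\kappa}\Big((h+1)(b+iw)+i(h-1)\big(u+(h+1)c\big)\Big).\end{gathered}\tag{2.4}$$
The cone is $\{h=1\}$. Its exterior is described by the same equations with $h<1$ and $E<0$. By (2.4), if $(u,c,b)$ is an analytic or $C^N$ function of $z$ near $z=1$, with $u\ne1$, then $(g,\phi)$ has the same regularity across the cone.

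**The slow variables.** Let
$$u=1-\frac U{\Lambda z},\qquad c=\frac V{\Lambda z},\qquad b=-\frac{\omega B}h,\qquad X=(U-1,\,V,\,2B-2).$$
Then $z'=\varepsilon U(1-z)/h$ and
$$\begin{gathered}U_z=\frac Uz+\frac{\Lambda h(1+u)V}{2U},\qquad V_z=\frac Vz+\frac{\Lambda h\big(\Lambda z(w-u^2)-2huV\big)}{U(1-z)},\\ B_z=\frac B{2z}+\frac{\Lambda z(w-uB)}{U(1-z)} .\end{gathered}\tag{2.5}$$
Since $\Lambda z(w-u^2)=U-B^2+hV+O(\varepsilon/|z|)$, this reads
$$X_z=\Lambda D\big(AX+G(z,X)\big),\quad D=\operatorname{diag}\Big(h,\frac h{1-z},\frac z{1-z}\Big),\quad A=\begin{pmatrix}0&1&0\\1&-h&-1\\0&0&-1\end{pmatrix}.\tag{2.6}$$
The function $G$ is holomorphic for $|X|\le\frac12$, $|z|\le4$, $|\arg z|<\pi$ and $\varepsilon/|z|^2$ small, including at $z=1$. It satisfies
$$|G|\le C(|X|^2+\varepsilon|z|^{-2}),\qquad |G_X|\le C(|X|+\varepsilon|z|^{-2}).\tag{2.7}$$

Let $\Delta=\sqrt{4/z-3}$ be positive on $(0,4/3)$ and continued through the upper half-plane. The eigenvalues and eigenvectors of $DA$ are
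$$\sigma_1=\frac2{1+\Delta},\quad\sigma_2=\frac2{1-\Delta},\quad\sigma_3=\sigma_1+\sigma_2=\frac z{z-1},\qquad v_j=(1,\sigma_j/h,\delta_{j3}).$$
We have $\sigma_2<\sigma_3<0<\sigma_1$ on $(0,1)$, and $1<\sigma_1<\sigma_2<\sigma_3$ on $(1,4/3)$. For $z>4/3$ we have $\sigma_2=\bar\sigma_1$ and $\operatorname{Im}\sigma_1=d\Theta/dz$. From
$$\int_1^{4/3}\sigma_1\,dz=\int_0^1\frac{16\Delta\,d\Delta}{(1+\Delta)(3+\Delta^2)^2}=\frac23-\frac{\log3}2+\frac\pi{6\sqrt3}$$
we get
$$\int_{1+\delta}^\lambda\operatorname{Re}\sigma_2\,dz=S(\lambda)-1-\log\delta+O(\delta).\tag{2.8}$$
The linear form $l(Z)=hZ_2-\sigma_1Z_1$ vanishes on $v_1$.

When $X$ is not yet small we use instead
$$y=\Big(u-1+\frac1{\Lambda z},\,c\Big),\qquad \gamma_\pm=-h(1\mp\Delta),\qquad y_\pm=y_1-\tfrac12\gamma_\pm y_2 .$$
Note that $\gamma_+\gamma_-=4(z-1)$ and $l(X)=\Lambda z\sigma_1y_-$. Note also that $B=2h\kappa q/(1-z)$ makes sense for $\varepsilon=0$.

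Let $\mathcal R=(|y|+\varepsilon)^2+\varepsilon|B-1|$. For small $y$ and bounded $B$, (2.3) gives $y_1'=(z-1)(2y_2+O(\mathcal R))$ and $y_2'=-2y_1-2hy_2+O(\mathcal R)$. Hence, for $z$ in a compact subset of $(0,\infty)\setminus\{4/3\}$,
$$y_\pm'=\gamma_\pm\big(y_\pm+O(\mathcal R)\big),\qquad B'=2h(1-B)+O(|y|+\varepsilon),\qquad \kappa=z+O(|y|+\varepsilon).\tag{2.9}$$

## 3. Preliminary results

From now on $\varepsilon$ is small, and $o(1)$ refers to $\varepsilon\to0$, uniformly in $\lambda\in I$. Constants do not depend on $\varepsilon$ unless so marked. Logarithms of functions of $(\lambda,\varepsilon)$ are continuous determinations. A solution of (2.6), possibly complex, is called *slow* on a set if $|X|\le C\varepsilon^{2/3}$ there. We put $I'=[1.39,1.51]$.

We begin with a standard fact; see [7].

**Lemma 3.1.** *Let $Z_z=\Lambda(\mathcal M(z)+o(1))Z$ on a compact interval, with $\mathcal M$ smooth, and let $\eta>0$.*

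*(i) If the real parts of the eigenvalues of $\mathcal M$ lie between continuous functions $\underline\sigma$ and $\overline\sigma$, then for $t<z$*
$$\Lambda\int_t^z(\underline\sigma-\eta)-C_\eta\le\log\frac{|Z(z)|}{|Z(t)|}\le\Lambda\int_t^z(\overline\sigma+\eta)+C_\eta .$$

*(ii) Suppose that a gap in the real parts splits the spectrum into a lower and an upper group, and write $Z=Z_-+Z_+$ accordingly. If $|Z_-|/|Z_+|$ is $O(1)$, or $o(1)$, at one point, it remains so to the right. It is $o(1)$ at any fixed positive distance, and (i) holds to the right with the upper group alone. The symmetric statement holds to the left.*

*Proof.* Using Lyapunov's equation, choose smooth Hermitian norms on the spectral subspaces in which each block has its numerical range within $\eta/2$ of the required bound. The derivatives of these choices contribute $O(1)=o(\Lambda)$. It remains to differentiate $\log|Z|$ and $\log|Z_\pm|$. ∎

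**Proposition 3.2.** *For $\lambda\in I$, the solution with regular centre reaches a point $z_0=\lambda+o(1)$ at which*
$$|(X_1,X_2)|=\varepsilon^{3/4+o(1)},\qquad X_3=O(\varepsilon),\qquad \log l(X)=O(\log\Lambda).$$
*Both $z_0$ and $X(z_0)$ are continuous in $(\lambda,\varepsilon)$.*

*Proof.* First let $\varepsilon=0$. Then $\kappa=\lambda$ and $(h,p)$ solves a planar system. The orbit stays in the simply connected region $\{h>1,\ -1<p<0,\ E>0\}$. It is bounded for $\rho\geq1$, because $h'\le1-h^2+2\lambda h$. The vector field divided by $E$ has divergence $-2h/E<0$, so there is no periodic orbit.

The equilibria in the closure of the region are the stable focus $(\sqrt\lambda,-1/\sqrt\lambda)$ and the saddle $(1,-1)$. By (2.2), the stable manifold of the saddle lies in $\{E=0\}$. There $h'=2-2h^2$, so its branch with $h>1$ is unbounded. By the Poincaré–Bendixson theorem the orbit tends to the focus. Thus $y\to0$, $y\neq0$ and $B\to1$.

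By compactness and continuous dependence, there is $\rho_1$ such that, for all $\lambda\in I$ and small $\varepsilon$, both $|y|$ and $|B-1|$ are small at $\rho_1$, while $|y|\ge C^{-1}$. We continue with (2.9) as long as $|y|\ge\varepsilon^{15/8}$.

If $|y_-|$ decays at a rate between $1$ and $3/2$, the equation for $B$ gives $|B-1|\le C(|y|+\varepsilon)$. Hence $\mathcal R/|y|=O(|y|+\varepsilon^{1/8})$. The elapsed time is $O(\log\Lambda)$, so $\kappa=\lambda+o(1)$. Therefore
$$(\log y_-)'=-\sqrt\lambda+i\sqrt{3\lambda-4}+O(|y|)+o(1),$$
which closes the bootstrap. We stop at $\rho=\frac{7}{4\sqrt\lambda}\log(1/\varepsilon)$, where $|y|=\varepsilon^{7/4+o(1)}$. ∎

**Proposition 3.3.** *If $z_0\in I'$ and $|X(z_0)|\le C\varepsilon^{2/3}$, the solution of (2.6) exists on $(1,z_0]$ and satisfies $|X|\le C(|X(z_0)|+\varepsilon)$ there.*

*Proof.* On $[1+\delta_0,z_0]$ all $\operatorname{Re}\sigma_j$ are positive, and we use Lemma 3.1 and (2.7). Near $z=1$ put $Y=X_1-hX_2$. Then
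$$\begin{gathered}X_{1,z}=\Lambda(X_1-Y+O(\varepsilon)),\qquad X_{3,z}=\Lambda\sigma_3(X_3+O(\varepsilon)),\\ Y_z=\Lambda\sigma_3(Y-X_3+O(\varepsilon))+O(\Lambda|X|).\end{gathered}$$
For small $\delta_0$ and $C\varepsilon\le\varrho\le C\varepsilon^{2/3}$, the set $\{|X_1|\le\varrho,\ |Y|\le\varrho/2,\ |X_3|\le\varrho/4\}$ is therefore invariant as $z$ decreases from $1+\delta_0$ to $1$. ∎

Next we work on a segment $z=1+te^{i\theta}$, $0<t\le\delta_0$, where $\delta_0$ is a small constant. We write $\hat X=(X_2,X_3)$.

**Lemma 3.4.** *A slow solution on the segment has a limit $X(1)$, which is determined by $a=X_1(1)$, and $|X-X(1)|\le C\Lambda t$. If $a$ is real, there is a real solution $H_a$, holomorphic near $z=1$, with the same limit.*

*Proof.* The first equation shows that $X_1$ is Lipschitz with constant $C\Lambda$. The other two read $t\partial_t\hat X=\Lambda\Phi(z,X)$, where
$$\partial_{\hat X}\Phi=\begin{pmatrix}z&h\\0&z\end{pmatrix}+O(\varepsilon^{2/3})$$
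has Hermitian part at least $1/4$. Let $\hat X(1)$ be the unique small zero of $\Phi(1,a,\cdot)$. Then
$$t\partial_t|\hat X-\hat X(1)|\ge\Lambda\big(\tfrac14|\hat X-\hat X(1)|-C\Lambda t\big),$$
and integration from $\delta_0$ gives the estimate.

At $z=1$, (2.3) gives $b=-\omega w/u$ and $w=u^2/(u^2+\varepsilon)$. Linearizing the equations for $c$ and $b$, we find that in the coordinates $(X_2,X_3/\omega)$ the matrix $\Lambda\partial_{\hat X}\Phi(1,X(1))$ is
$$\mathcal N=\frac\Lambda U(u+\omega J),\qquad J=\frac1u\begin{pmatrix}-\omega&1\\-u^2-\varepsilon&\omega\end{pmatrix},\qquad J^2=-1 .$$
Its eigenvalues are not real, and the Briot–Bouquet theorem gives $H_a$. ∎

With $u$ and $U$ evaluated at $z=1$, set
$$\nu=\Lambda(u+i\omega)/U,\qquad \chi(Z)=(u+i\omega)Z_2-iZ_3/\omega .$$
Then $\chi$ is a left eigenvector of $\mathcal N$ for the eigenvalue $\nu$. Moreover $\nu=\Lambda(1+o(1))$ and $\operatorname{Im}\nu\to+\infty$.

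Let $X,\tilde X$ be slow solutions with the same real $a$, and consider
$$Z_z=\Lambda D(A+\mathcal E)Z,\qquad \mathcal E=\int_0^1G_X\big(z,X+\theta(\tilde X-X)\big)\,d\theta .\tag{3.1}$$
This equation is solved by $\tilde X-X$, and for $\tilde X=X$ it is the variational equation. As above,
$$t\partial_t|\hat Z|\ge\Lambda\big(\tfrac14|\hat Z|-C|Z_1|\big),\qquad|\partial_tZ_1|\le C\Lambda|Z| .\tag{3.2}$$
So $|Z|$ grows at most by a factor $Ce^{C\delta\Lambda}$ as $t$ decreases from $\delta$ to $0$, and $Z_1(1)$ exists. We call $Z$ *pinned* if $Z_1(1)=0$.

**Lemma 3.5.** *Let $Z$ be pinned.*

*(i) We have $|Z_1|\le Ct|\hat Z|$, and $[Z]=\lim_{t\to0}t^{-\nu}\chi(Z)$ exists. We write $[Z]_R$ or $[Z]_L$ when the segment lies to the right or to the left of $1$. If $Z$ is real, then $[Z]=0$ only for $Z\equiv0$.*

*(ii) If $X,\tilde X,Z$ are holomorphic in an upper or a lower half-disc at $1$, then $[Z]_L=e^{i\pi\nu}[Z]_R$ or $[Z]_L=e^{-i\pi\nu}[Z]_R$, respectively.*

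*(iii) For fixed $\delta\le\delta_0$ and $t\le\delta$, regarding $Z$ as a function of $t$,*
$$|Z(t)|\le(t/\delta)^{\operatorname{Re}\nu}e^{(C\delta+o(1))\Lambda}|Z(\delta)| .$$
*If $Z$ is real and nonzero, then*
$$\log[Z]=\log\chi(Z(\delta))-\Lambda\log\delta+(O(\delta)+o(1))\Lambda .$$

*Parts (i) and (ii) hold on arbitrarily short segments, and so apply with $\tilde X=H_a$.*

*Proof.* By (3.2), the inequality $|\hat Z|\le8C|Z_1|$ persists as $t$ decreases, and it forces $Z_1(1)\ne0$ unless $Z\equiv0$. Hence the opposite inequality holds throughout, and $t\partial_t|\hat Z|\ge\Lambda|\hat Z|/8$. Consequently
$$|Z_1|\le C\Lambda\int_0^t|\hat Z|\le Ct|\hat Z| .$$

Since $|\mathcal E-\mathcal E(1)|\le C\min(\varepsilon^{2/3},\Lambda t)$, the vector $\zeta=(Z_2,Z_3/\omega)$ satisfies
$$t\partial_t\zeta=\big(\mathcal N+O(\Lambda t\,m(t))\big)\zeta,\qquad m(t)=1+\frac{\min(\varepsilon^{2/3},\Lambda t)}{\omega t}.$$
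Here $\int_0^\delta m=\delta+O(\varepsilon^{1/6}\log\Lambda)$. The group $e^{\theta J}$, $\theta\in\mathbb R$, is uniformly bounded, so
$$|\partial_t(t^{-\mathcal N}\zeta)|\le C\Lambda m\,|t^{-\mathcal N}\zeta| .$$
This proves (i) and (iii), because $|\chi(Z)|\asymp|\zeta|$ for real $Z$. On a short segment the same argument works with $m\le C_\varepsilon$.

In a half-disc, the derivative of $(z-1)^{-\mathcal N}\zeta$ is bounded by $C_\varepsilon$ times its modulus. So this function has a single limit at $1$, which is (ii). ∎

These limits are locally uniform in parameters, so they depend continuously on them.

## 4. On the singular part at the light cone

In this section and the next, $X$ is the solution with regular centre, $z_0$ is given by Proposition 3.2, and $a=X_1(1)$. By Proposition 3.3, $X$ is slow on $(1,z_0]$ and $|a|\le\varepsilon^{3/4+o(1)}$. Our aim is to arrange that $[X-H_a]_R=0$.

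**Lemma 4.1 (Winding Lemma).** *The variational equation along $X$ has a real pinned solution $Z^2$, continuous in $(\lambda,\varepsilon)$, with $|Z^2(z_0)|=1$ and $Z^2_3(z_0)=0$. Every pinned solution with $Z_3(z_0)=0$ is a multiple of it, and*
$$\log[Z^2]_R=\Lambda\big(1-S(\lambda)+o(1)\big),\qquad \log l(Z^2(z_0))=-i\Lambda\Theta(\lambda)+o(\Lambda).\tag{4.1}$$
*Furthermore, let $\tilde X$ be a slow solution on $(1,z_0]$ with $\tilde X_1(1)=a$, and let $Z=\tilde X-X$. If $Z_3(z_0)=o(|Z(z_0)|)$, then for some $k\in\mathbb C$*
$$Z(z_0)=k\big(Z^2(z_0)+o(1)\big),\qquad[Z]_R=k(1+o(1))[Z^2]_R .\tag{4.2}$$

*Proof. Step 1: the linear solutions.* Fix a small $\delta$. By Lemma 3.5(i) the pinned solutions form a plane, and at $1+\delta/2$ they make a definite angle with $v_1$. By Lemma 3.1, their $v_1$-component is $o(|Z|)$ on $[1+\delta,\frac43-\delta]$.

Let $Z^3$ be a real pinned solution with no $v_2$-component at $1+\delta$, normalized by $|Z^3(z_0)|=1$. It is a multiple of $v_3+o(1)$ on $[1+\delta,z_0]$, so $Z_3^3(z_0)\neq0$. Thus $Z^2$ exists and is unique up to sign.

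By Lemma 3.1 applied leftwards, $Z^2_3=o(|Z^2|)$ on $[1+\delta,z_0]$. So $Z^2$ is a multiple of $v_2+o(1)$ on $[1+\delta,\frac43-\delta]$, and we choose the sign which makes this multiple positive. On $[\frac43-\delta,z_0]$ we have $\operatorname{Re}(\sigma_2-\sigma_1)=O(\sqrt\delta)$. Hence, by (2.8),
$$\log|Z^2(1+\delta)|=\Lambda\big(1-S(\lambda)+\log\delta+O(\sqrt\delta)+o(1)\big).$$
Also $\operatorname{Re}\chi(Z^2(1+\delta))>0$. Lemma 3.5(iii) now gives the first formula in (4.1), since $\delta$ is arbitrary.

The vector $(Z_1^2,Z_2^2)$ turns by $O(\delta\Lambda)$ on $|z-\frac43|\le\delta$. On $[\frac43+\delta,z_0]$ we have $|l(Z^2)|\asymp|Z^2|$ and $\partial_z\log l(Z^2)=\Lambda(\sigma_2+o(1))$. This gives the second formula.

*Step 2: the nonlinear difference.* Let $Z^1$ be a real solution of the variational equation such that $Z^1(z_0),Z^2(z_0)$ is an orthonormal basis of $\{Z_3=0\}$. Put
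$$\varrho=|Z(z_0)|,\qquad e_j(z)=\exp\Big(-\Lambda\int_z^{z_0}\operatorname{Re}\sigma_j\Big).$$
Then $e_1e_2=e_3$, $e_2\le e_1$, and $e_1\ge e^{-C\Lambda}$.

Fix a small $\eta$, and then $\delta\ll\eta^2$. The estimate of the $v_1$-component in Step 1 applies also to the pinned solution $Z$ of (3.1). Lemmas 3.1 and 3.5(iii), together with (3.2), give
$$|Z^j|\le C_\eta\, e_j\,e_3^{-\eta},\qquad|Z|\le C_\eta\,\varrho\, e_2\,e_3^{-\eta}\qquad\text{on }(1,z_0].$$
By Liouville's formula, $|\det(Z^1,Z^2,Z^3)|\ge C^{-1}e_3^{2+\eta}$. So the $j$-th element of the dual basis is bounded by $C_\eta e_j^{-1}e_3^{-3\eta}$.

The function $Z$ solves the variational equation with a forcing term $O(\Lambda\sigma_3|Z|^2)$, and $\Lambda\sigma_3=\partial_z\log e_3$. Writing $Z=\sum k_j(z)Z^j$, we obtain
$$|\partial_zk_j|\le C_\eta\varrho^2\,\frac{e_2^2}{e_j}\,e_3^{-5\eta}\,\partial_z\log e_3 .$$
For $j=1,2$ we have $e_2^2/e_j\le e_3^{1/2}$, so $k_1$ and $k_2$ vary by $O(\varrho^2)$. For $j=3$ we have $e_2^2/e_3=e_3/e_1^2\le1$. This quotient is therefore at most $e^{C\eta\Lambda}e_3^{6\eta}$, and $|k_3(1)|\le C_\eta\varrho\,e^{C\eta\Lambda}$.

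The bounds on $Z$ and on the dual basis give $k_1(1)=0$. It follows that $k_1(z_0)=O(\varrho^2)$, and that $k_1=o(|z-1|^{\operatorname{Re}\nu})$ as $z\to1$. Hence
$$[Z]_R=k_2(1)[Z^2]_R+k_3(1)[Z^3]_R .$$
Since $\int_1^{4/3}\sigma_1\ge\frac13$, we have $|[Z^3]_R|\le e^{(C\eta-1/3)\Lambda}|[Z^2]_R|$. Finally $k_3(z_0)=o(\varrho)$ by assumption. Thus (4.2) holds with $k=k_2(z_0)$. ∎

We shall compare $X$ with a complex solution that extends far beyond the cone. Let
$$\Omega=\{0\le\operatorname{Im}z\le2,\quad K\omega-\vartheta\operatorname{Im}z\le\operatorname{Re}z\le z_0+\vartheta\operatorname{Im}z\},$$
and let $P$ be the upper right vertex of this trapezoid. We fix $\vartheta>0$ so small that $\operatorname{Im}\sigma_1>\vartheta\operatorname{Re}\sigma_1$ on its right side, for all $z_0\in I'$. On $\Omega$ we have $|z|\ge K\omega/2$. Functions on $\Omega$ are understood to be holomorphic inside and continuous on $\Omega\setminus\{1\}$.

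**Proposition 4.2.** *For large fixed $K$ and small $\varepsilon$, there is a solution $W$ of (2.6) on $\Omega$, continuous in $(\lambda,\varepsilon)$, such that $W_1(1)=a$ and*
$$|W|\le C(\varepsilon^{2/3}+\varepsilon|z|^{-2}),\tag{4.3}$$
*with $C$ independent of $K$. With $k=-l(X(z_0))/l(Z^2(z_0))$,*
$$[W-X]_R=k(1+o(1))[Z^2]_R,\qquad[\overline W-X]_R=\bar k(1+o(1))[Z^2]_R .\tag{4.4}$$

*Proof.* We impose $W_1(z_0)=\mu$ and $W_2(P)=W_3(P)=0$, where $|\mu|\le\varepsilon^{2/3}$. Write the solution of the linear problem in Lemma A.1 as $\mu Y^0+\mathcal T\psi$. By that lemma and (2.7), the map $Y\mapsto\mathcal TG(z,\mu Y^0+Y)$ preserves a ball $\sup|z^2Y|\le C\varepsilon$, and its Lipschitz constant there is $O(\varepsilon^{2/3}+K^{-2})$.

We obtain a solution $W_\mu$ which satisfies (4.3) and is holomorphic in $\mu$. By uniqueness and compactness it is continuous in all parameters. Moreover
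$$W_\mu(z_0)-X(z_0)=\mu\,(v_1+o(1))-X(z_0)+O(\varepsilon).\tag{4.5}$$

Let $\alpha(\xi)=\tilde X_1(1)-a$, where $\tilde X$ is the solution with $\tilde X(z_0)=X(z_0)+\xi$. This function is holomorphic for $|\xi|\le C\varepsilon^{2/3}$. The vector $v_1(z_0)$ stays away from the complex multiples of real vectors. So (4.2) shows that $\alpha(\mu(v_1+o(1)))\ne0$ for $\mu\ne0$. The zero of $\alpha(\mu v_1)$ at $\mu=0$ is simple, since $v_1$ is not the value at $z_0$ of a pinned solution.

On the circle $|\mu|=\varepsilon^{2/3}$, the right side of (4.5) is $\mu(v_1+o(1))$. By homotopy and the argument principle, $\alpha(W_\mu(z_0)-X(z_0))$ has exactly one zero in the disc. This zero depends continuously on the parameters, and it defines $W$.

For $Z=W-X$, Proposition 3.2 and (4.5) give $|Z(z_0)|\asymp|\mu|+|X(z_0)|$ and $Z_3(z_0)=o(|Z(z_0)|)$. Thus (4.2) applies to $W$ and to $\overline W$. Applying $l$ to (4.5) identifies $k$. ∎

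**Lemma 4.3 (Stokes Lemma).** *If $K$ is large and fixed, then $[W-\overline W]_L\neq0$ for small $\varepsilon$, and*
$$\log[W-\overline W]_L=\Lambda(1+o(1)).$$

*Proof.* On $[K\omega,1)$ let $Z=\operatorname{Im}W$.

*Step 1: $|Z_3(2K\omega)|$ is bounded away from zero.* Suppose that it tends to zero along a sequence $\varepsilon\to0$. Put $z=\omega\zeta$, and let $U,V,B$ refer to $W$. By (4.3) and Montel's theorem, a subsequence converges inside the limiting sector. By the third equation in (2.5), $B$ converges up to the boundary.

In the limit, the first two equations in (2.5) give $V=0$ and $U=B^2$. With $t=\zeta^2$, the third becomes
$$\frac{dB}{dt}=\frac B{4t}+\frac{1-B}{B^2}.\tag{4.6}$$
The limit $B$ is defined for all large $t$ in the closed upper half-plane, and $B=1+O(1/t)$. It is real at $t=4K^2$, and hence on $[4K^2,\infty)$.

On the negative axis, $B$ and $\bar B$ both solve (4.6). Their difference solves a linear equation with coefficient $-1+O(1/t)$ and stays bounded as $t\to-\infty$, so it vanishes. By Schwarz reflection, $B=\sum b_nt^{-n}$ is holomorphic at infinity.

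However, (4.6) can be written as
$$B=1+\frac{B^3}{4t}-B^2\frac{dB}{dt}.$$
This gives $b_0=1$, $b_1=\frac14$ and, by induction, $b_{n+1}\ge nb_n>0$ for $n\geq1$. So the series diverges, which is a contradiction.

*Step 2: transport to the cone.* The function $Z$ is a real pinned solution of (3.1) for the pair $W,\overline W$. Here $|\mathcal E|\le C(\varepsilon^{2/3}+\varepsilon/z^2)\le CK^{-2}$. The vectors $v_j$ form a basis which is smooth in $h\in[0,1)$. Writing $Z=\sum\xi_jv_j$, so that $\xi_3=Z_3$, we have on $[K\omega,1-\delta]$
$$\begin{aligned}\partial_z\xi_j&=\Lambda\sigma_j\xi_j+\Lambda h\,O(|\mathcal E|+\varepsilon/z)|\xi|\qquad(j=1,2),\\ \partial_z\xi_3&=\Lambda\sigma_3\big(\xi_3+O(|\mathcal E||\xi|)\big).\end{aligned}$$
The constants are absolute for $z\le\frac12$, and $\mathcal E=o(1)$ for $z\geq\frac12$. Both $\sigma_1-\sigma_3$ and $\sigma_3-\sigma_2$ are at least $h/C$.

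Hence, for large $K$, the inequality $|\xi_1|\le\max(|\xi_2|,|\xi_3|)$ propagates to the left. It holds at $1-\delta$ by Lemmas 3.5(i) and 3.1, so it holds on the whole interval. It follows that $|\xi_2|\le|\xi_3|$ propagates to the right.

If this last inequality failed at $2K\omega$, it would fail on $[K\omega,2K\omega]$. Then $|\xi|\asymp|\xi_2|$ would decrease on that interval by a factor $\exp(-C^{-1}\omega^{-1/2})$, contradicting Step 1. Thus $|\xi|\le C|\xi_3|$ on $[2K\omega,1-\delta]$, and
$$\log|Z_3(1-\delta)|=\Lambda\int_0^{1-\delta}\sigma_3\,dz+o(\Lambda)=\Lambda\big(1-\delta+\log\delta+o(1)\big).$$

At $1-\delta$ we have $\operatorname{Im}\chi(Z)=\omega Z_2-Z_3/\omega\ne0$. So $\chi(Z(1-\delta))$ has a bounded continuous argument as a function of $(\lambda,\varepsilon)$. Lemma 3.5(iii) concludes the proof, since $\delta$ is arbitrary. ∎

## 5. Proof of Theorem 1.1

The solutions $X$, $H_a$, $W$ and $\overline{W(\bar z)}$ all have the same value of $a$. By Lemma 3.5(ii),
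$$[W-\overline W]_L=e^{i\pi\nu}[W-H_a]_R-e^{-i\pi\nu}[\overline W-H_a]_R .$$
Adding and subtracting $X$, we obtain the exact identity
$$2i\sin(\pi\nu)\,[X-H_a]_R=\Sigma+T,\tag{5.1}$$
where
$$\Sigma=[W-\overline W]_L,\qquad T=e^{-i\pi\nu}[\overline W-X]_R-e^{i\pi\nu}[W-X]_R .$$

Since $\operatorname{Im}\nu\to+\infty$, (4.4) gives $T=e^{-i\pi\nu}\bar k\,[Z^2]_R(1+o(1))$. By Proposition 3.2 and (4.1), $\log\bar k=-i\Lambda\Theta(\lambda)+o(\Lambda)$. Together with the Stokes Lemma, this shows that on a half-strip $I\times[\Lambda_0,\infty)$ the function $-T/\Sigma$ has a continuous logarithm
$$\mathcal L(\lambda,\Lambda)=-\Lambda\Big(S(\lambda)+i\big(\pi+\Theta(\lambda)\big)+o(1)\Big).\tag{5.2}$$

For large $\Lambda_0$ we have $\operatorname{Re}\mathcal L>0$ on $\lambda=7/5$ and $\operatorname{Re}\mathcal L<0$ on $\lambda=3/2$. For each large $n$, the function $\operatorname{Im}\mathcal L+2\pi n$ is positive on $\Lambda=\Lambda_0$ and negative when $\Lambda$ is large enough. The Poincaré–Miranda theorem gives a point $(\lambda_n,\Lambda_n)$ at which $\mathcal L=-2\pi in$.

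At this point $\Sigma+T=0$. As $\nu$ is not real, (5.1) gives $[X-H_a]_R=0$, and so $X=H_a$ near $z=1$ by Lemma 3.5(i). By (2.4), the solution is analytic across the cone.

Since $\mathcal L$ is locally bounded, $\Lambda_n\to\infty$. Then (5.2) yields $\lambda_n\to\lambda_*$ and $\Lambda_n(\pi+\Theta(\lambda_*))\sim2\pi n$. On the cone $u=1-\frac12\omega_n^2(1+o(1))$, which gives the formula for $2M/r$. ∎

## 6. Naked singularities and concluding remarks

**Proof of Theorem 1.2.** We look for an exterior orbit with the same value of $a$ as the interior one. Recall that $|a|<\varepsilon^{2/3}$. In the exterior, $x$ increases as $\rho$ decreases.

*Step 1: the limit $\varepsilon=0$.* Let $0<\kappa<1/3$. The planar system for $(h,p)$ has the saddles $Q_\pm=\pm(\sqrt\kappa,-1/\sqrt\kappa)$ and the source $(-1,1)$. The trapezoid
$$\mathcal Q=\{|p|<1/\sqrt\kappa,\quad-1<h<-\kappa p\}$$
is invariant for decreasing $\rho$. Indeed, $pp'>0$ on its vertical sides, $h'=-\kappa(1-p)^2$ on its base, and
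$$(h+\kappa p)'=(1-3\kappa)(1-h^2/\kappa)>0$$
on its top.

The eigendirections at $Q_+$ have slopes $dh/dp=2\sqrt\kappa(1-\kappa)/\gamma_\pm$. The unstable slope is positive. The stable slope is less than $-\kappa$, because $(1-3\kappa)(1-\kappa)>0$. By the symmetry $(\rho,h,p)\mapsto-(\rho,h,p)$, the two slopes are exchanged at $Q_-$.

So the stable branch of $Q_+$ with $h<\sqrt\kappa$ lies in $\mathcal Q$; this is the branch with $y_-<0$ near $Q_+$. No unstable branch of $Q_\pm$ lies in $\overline{\mathcal Q}$, and $\mathcal Q$ contains no equilibrium. By the Poincaré–Bendixson theorem, this stable branch tends to $(-1,1)$ as $\rho\to-\infty$.

*Step 2: shooting towards the cone.* Fix a large $C_1$ and then a small $\varrho$. Let $\beta(\rho)=\varrho e^{-\rho/4}+\varepsilon^{5/3}$. At $\rho=0$ take the segment of initial data
$$h=\tfrac12,\qquad B=1,\qquad y_-=-\varrho,\qquad|y_+|\le\beta(0).$$
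We follow each orbit as long as
$$|y_\pm|\le\beta,\qquad|B-1|\le C_1(\varrho e^{-\rho/4}+\varepsilon).\tag{6.1}$$
Under (6.1), $h=\frac12+O(\varrho)$ until $\rho=7\log(1/\varepsilon)$. After that time the solution is slow and $z$ increases towards $1$. Moreover $\mathcal R\le C(\varrho+\varepsilon^{1/3})\beta$. Since $\gamma_-\le-2$ and $\gamma_+>0$, (2.9) shows that an orbit can leave (6.1) only through $|y_+|=\beta$, and that it does so transversally.

Assign to each orbit the value of $y_+/\beta$ at its exit time, or at $\rho=\infty$ if it never exits. In the latter case this value is $-X_1(1)/(2\varepsilon^{2/3})$. The assignment is continuous at exiting orbits by transversality. It is continuous at the others because $X_1$ is Lipschitz in $z$ and $\gamma_+$ vanishes at $z=1$. It equals $\pm1$ at the ends of the segment. So some orbit reaches $z=1$ with $X_1(1)=a$.

*Step 3: the far end.* As $\varepsilon\to0$, every limit point of the chosen initial data has an orbit that satisfies (6.1) with $\varepsilon=0$. It therefore lies on the branch of Step 1, with $\kappa=\frac14+O(\varrho)$. Along that branch $q\to0$ as $\rho\to-\infty$.

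For every $\varepsilon$, the line $(h,p,q)=(-1,1,0)$ consists of equilibria of (2.1). At $\varepsilon=0$ its transverse eigenvalues are $2-2\kappa$, $2$ and $2$. By continuous dependence and normal hyperbolicity, for small $\varepsilon$ the chosen orbit tends, as $\rho\to-\infty$, to a point of this line with $\kappa=\kappa_\infty\in(0,1)$. Along the orbit $E<0$ and $h<1$, and (2.2) then gives $h>-1$.

By (2.2), $E$ decays exponentially as $\rho\to-\infty$. The quotient $m=(1+h)/|E|$ solves $m'=(2+2\kappa p)m-1$, so $m\to1/(2+2\kappa_\infty)$ and $u\to\kappa_\infty$. Also $x\to\infty$. Hence $1+u$ is positive and bounded on $0\le x<\infty$, which is property 2.

Along an ingoing null geodesic, $d\log r=(1+h)\,d\rho$, and the affine parameter is proportional to $\int r^2E\,d\rho$. Both integrals converge at $\rho=-\infty$, which is property 3.

*Step 4: regularity.* On either side of $z=1$, the difference $Z=X-H_a$ is $O(|z-1|^{\operatorname{Re}\nu})$ by the proof of Lemma 3.5. It solves $(z-1)Z_z=\Psi(z,Z)$, with $\Psi$ holomorphic and $\Psi(z,0)=0$. Hence $\partial_z^jZ=O(|z-1|^{\operatorname{Re}\nu-j})$ for every $j$. Since $\operatorname{Re}\nu>\omega^{-2}$, the glued solution is of class $C^N$, and (2.4) gives property 1. ∎

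**Concluding remarks.**

*The solution found numerically.* Theorem 1.1 concerns small frequencies. It does not establish the particular solution with $\omega\approx1.9154$. On our solutions $1-u$ is small at the cone, a range in which the authors of [9] report numerical difficulties.

*The two continuations.* The interiors of Theorem 1.1 have both an analytic local continuation and the naked continuation of Theorem 1.2. We do not claim that these coincide, so we do not obtain a $C^\infty$ naked singularity.

*Asymptotic flatness.* The spacetimes of Theorem 1.2 are exactly self-similar, and so they are not asymptotically flat. We have not carried out a truncation at large radius as in [4].

## Appendix A. A linear estimate

**Lemma A.1.** *There are $K_0$ and $C$ with the following property. Let $K\ge K_0$, $K\omega\le\frac12$ and $z_0\in I'$. For every $\mu\in\mathbb C$ and every bounded $\psi$ on $\Omega$, the problem*
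$$Y_z=\Lambda D(AY+\psi),\qquad Y_1(z_0)=\mu,\qquad Y_2(P)=Y_3(P)=0$$
*has a unique solution, and*
$$\sup|z^jY|\le C\big(|\mu|+\sup|z^j\psi|\big),\qquad j=0,2 .$$
*The solution $Y^0$ with $\mu=1$ and $\psi=0$ satisfies $Y^0(z_0)=v_1+o(1)$.*

*Proof.* Every solution of the differential equation is bounded near $z=1$, by the argument following (3.2). As there are three boundary conditions, the estimate implies existence and uniqueness. The function $z^2Y$ solves the same equation with forcing $z^2\psi+O(K^{-2})z^2Y$, so it suffices to treat $j=0$.

*The geometry of $\Omega$.* An exponential $e^{\sigma\zeta}$ with $\sigma\ne0$ is unbounded on $\mathbb C$. It is bounded on the tangent cone of $\Omega$ at a boundary point only if $\bar\sigma$ lies in the outward normal cone there. The outward normals of the four sides are $-i$, $\pm1-i\vartheta$ and $i$.

In the upper half-plane $\Delta$ lies in the fourth quadrant. Hence on $\Omega$
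$$\operatorname{Re}\sigma_1>0,\qquad\operatorname{Im}\sigma_1\geq0,\qquad\operatorname{Im}\sigma_2\le0,\qquad\operatorname{Im}\sigma_3\le0 .$$
The same inequalities hold for limits of $\sigma_j/|\sigma_j|$ as $z\to0$ or $z\to1$. On the top side $|\Delta^2+3|\le2$, so $\operatorname{Re}\Delta<1$ and $\operatorname{Re}\sigma_2>0$. There also $\operatorname{Re}\sigma_3>0$. With the choice of $\vartheta$ we conclude:

(∗) *$e^{\sigma_1\zeta}$ can be bounded only on the tangent cone at $z_0$, and $e^{\sigma_2\zeta}$, $e^{\sigma_3\zeta}$ only on the tangent cone at $P$.*

*The estimate.* If it fails, there is a sequence of solutions with $K\to\infty$, $\sup|Y|=1$ and $|\mu|+\sup|\psi|\to0$. Let $z_n$ be any sequence of points of $\Omega\setminus\{1\}$. We show that $Y(z_n)\to0$ along a subsequence, which is a contradiction.

First put $z=z_n+\zeta/(\Lambda|\sigma_3(z_n)|)$. This scale is $o(|z_n|)$ and $o(|z_n-1|)$. The rescaled domains converge to $\mathbb C$ or to a translate of a tangent cone. The equation $Y_{3,z}=\Lambda\sigma_3(Y_3-\psi_3)$ shows that $Y_3$ converges, up to the boundary, to a bounded exponential. By (∗) and $Y_3(P)=0$ the limit vanishes. Hence $\sup|Y_3|\to0$.

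Next suppose that $z_n$ stays away from $1$, and use the scale $1/(\Lambda|z_n|^{1/2})$. Then $(Y_1,Y_2)$ converges to a bounded solution of a system with constant coefficients, whose eigenvalues are the limits of $\sigma_1/|h|$ and $\sigma_2/|h|$. We apply (∗) to its two components, successively in the case of the Jordan block at $z=4/3$. Only a multiple of $v_1$ at $z_0$, or of $v_2$ at $P$, can survive. The boundary conditions exclude both.

Finally suppose that $z_n\to1$, and use the scale $1/\Lambda$. Then $Y_1$ converges up to the boundary, and $Y_2$ converges with its derivative in the interior. In the limit the second equation gives $Y_2=Y_1$. So $Y_1$ is a multiple of $e^\zeta$ which is bounded on $\mathbb C$ or on an upper half-plane, and it vanishes. Therefore $\sup|Y_1|\to0$. Near $z=1$ we now have $Y_{2,z}=\Lambda\sigma_3(Y_2+o(1))$, and the argument used for $Y_3$ gives $Y_2(z_n)\to0$.

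For the last assertion, rescale the bounded solution $Y^0$ at $z_0$. By (∗) every limit is a multiple of $v_1e^{\sigma_1\zeta}$, and $Y_1^0(z_0)=1$. ∎

## References

1. P. Bizoń, D. Maison, A. Wasserman, *Self-similar solutions of semilinear wave equations with a focusing nonlinearity*, Nonlinearity 20 (2007).
2. P. Bizoń, A. Wasserman, *On the existence of self-similar spherically symmetric wave maps coupled to gravity*, Class. Quantum Grav. 19 (2002).
3. P. R. Brady, *Self-similar scalar field collapse: naked singularities and critical behavior*, Phys. Rev. D 51 (1995).
4. D. Christodoulou, *Examples of naked singularity formation in the gravitational collapse of a scalar field*, Ann. of Math. 140 (1994).
5. S. Cicortas, C. Kehle, *Discretely self-similar exterior-naked singularities for the Einstein-scalar field system*, preprint (2024).
6. S. Cicortas, I. Rodnianski, *On critical collapse in the (2+1)-dimensional Einstein-scalar field system*, arXiv:2612.15843.
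7. W. A. Coppel, *Dichotomies in Stability Theory*, Lecture Notes in Math. 629, Springer, 1978.
8. Y. Guo, M. Hadžić, J. Jang, *Naked singularities in the Einstein–Euler system*, Ann. PDE 9 (2023).
9. E. W. Hirschmann, D. M. Eardley, *Universal scaling and echoing in gravitational collapse of a complex scalar field*, Phys. Rev. D 51 (1995), 4198.
10. K. U. Kristiansen, P. Szmolyan, *Analytic weak-stable manifolds in unfoldings of saddle-nodes*, arXiv:2403.01488.
11. M. D. Kruskal, H. Segur, *Asymptotics beyond all orders in a model of crystal growth*, Stud. Appl. Math. 85 (1991).
12. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On the implosion of a compressible fluid I: smooth self-similar inviscid profiles*, Ann. of Math. 196 (2022).
13. A. I. Neishtadt, *Persistence of stability loss for dynamical bifurcations I*, Differential Equations 23 (1987).
14. M. Reiterer, E. Trubowitz, *Choptuik's critical spacetime exists*, Comm. Math. Phys. 368 (2019).
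15. W. Zheng, *A construction of charged naked singularities for the Einstein–Maxwell-charged scalar field equations in 3+1 dimensions*, arXiv:2609.33168.
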